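\documentclass{article}
\usepackage{latexsym}
\usepackage{amssymb,amsmath}
\def\Pic{\mathrm{Pic}}
\def\O{\mathcal{O}}
\def\M{\mathcal{M}}
\def\Z{\mathbb{Z}}
\def\C{\mathbb{C}}
\def\res{\mathrm{res}}
\def\ord{\mathrm{ord}}
\def\Supp{\mathrm{Supp}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\proof}{\noindent{\it Proof.}\ }
\newcommand{\qed}{\hfill $\Box$\medskip}

\begin{document}

\title{The irreducible components of the Petri loci}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $P^r_{g,n}\subset\M_g$ be the locus of complex curves carrying a $g^r_n$ whose Petri map is not injective. Suppose that $n\le g-1$ and that the Brill-Noether number $\rho(g,r,n)$ is non-negative. We prove that $P^r_{g,n}$ is an irreducible divisor for every $r\ge2$, and that $P^1_{g,n}$ is a union of exactly $n-[g/2]$ irreducible divisors. This gives the list of all divisorial components of the Petri locus in every genus. Each of them arises from a Brill-Noether divisor by repeatedly gluing two points and smoothing the node, and in particular its closure meets $\Delta_0$.
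\end{abstract}

\section{Introduction}

Let $C$ be a smooth connected complex projective curve of genus $g\ge3$, with canonical sheaf $K$. A linear series $(L,V)$ of degree $n$ and dimension $r$ on $C$ has a \emph{Petri map}
\[
\mu_0:V\otimes H^0(KL^{-1})\longrightarrow H^0(K).
\]
We write $P^r_{g,n}\subset\M_g$ for the set of curves having a $g^r_n$, complete or not, for which $\mu_0$ has a kernel. The union $P_g$ of these sets is the \emph{Petri locus}, and Gieseker \cite{Gi} proved that $P_g\ne\M_g$. By Serre duality the degrees $n\le g-1$ suffice to cover $P_g$, and we keep to this range. Put
\[
\rho(g,r,n)=g-(r+1)(g-n+r).
\]

When $\rho=-1$ the locus $P^r_{g,n}$ is a Brill-Noether divisor, irreducible by Eisenbud-Harris \cite{EH89} and Steffen \cite{St}. Much less is known for $\rho\ge0$. Farkas \cite{Fa05,Fa07} found a divisorial component in every case; for pencils see also \cite{CT}. Bruno and Sernesi proved that $P^1_{g,n}$ has a divisorial component whose closure meets the boundary divisor $\Delta_0$ \cite{BS}. They conjectured that $P^r_{g,n}$ has pure codimension one, and proved it away from the curves carrying a $g^{r+1}_n$ \cite{BS11}; the question is raised again in \cite{LC20}. The locus $P^1_{g,g-1}$ is the irreducible divisor of vanishing theta-nulls \cite{Te88}, and divisor classes of Petri loci are computed in \cite{Fa07,FR}. The whole of $P_g$ is a divisor for $g\le13$ \cite{LC10}, but in genus $18$ it has a component of codimension two, for which $\rho=-2$ \cite{LC20}.

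Here we determine all the components of $P^r_{g,n}$, for every $r$.

\begin{theorem}\label{T:main}
Let $r\ge1$, $n\le g-1$ and $\rho(g,r,n)\ge0$.
\begin{itemize}
\item[(i)] If $r\ge2$, then $P^r_{g,n}$ is an irreducible divisor. Its closure contains every curve obtained by identifying two points on a curve of $P^r_{g-1,n-1}$.
\item[(ii)] $P^1_{g,n}$ has exactly $n-[g/2]$ irreducible components. All of them are divisors, and their closures meet $\Delta_0$.
\end{itemize}
\end{theorem}

Some bound on $n$ is necessary, since $P^1_{g,2g-4}$ is the hyperelliptic locus. The main point of the theorem is the irreducibility in (i). It comes from the following classification.

\begin{theorem}\label{T:list}
The divisorial components of $P_g$ are in bijection with the pairs of integers $(a,b)$ such that $2\le a\le b$ and $ab\le g+1$. A general curve of the component $D_g^{a,b}$ has a globally generated line bundle with $h^0=a$ and $h^1=b$, whose Petri map has kernel spanned by one tensor of rank $a$. If $ab\le g$, the closure of $D^{a,b}_g$ contains every curve obtained by identifying two points on a curve of $D^{a,b}_{g-1}$.
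\end{theorem}

As in \cite{BS}, we argue by induction on $g$ through nodal curves. The limits that matter for us, however, are those in which the sheaf is \emph{not} invertible. At such a limit the space of elements of $\ker(\mu_0)$ is nonsingular, under a mild condition. Hence a component in genus $g-1$ gives rise to exactly one component in genus $g$. The difficulty is to show that a component which does not arise in this way is a Brill-Noether divisor. We degenerate it to a curve of genus two attached at a Weierstrass point to a chain of elliptic curves. A study of the monodromy in genus one and two shows that the limit line bundle is described by a Young tableau, which fills a rectangle of $g+1$ boxes. An estimate for the rank of the tensor then gives $\rho=-1$.

Several tools are borrowed. The order of an element of $\ker(\mu_0)$ and its behaviour at a node come from \cite{EH83}, and were applied to Petri divisors in \cite{Fa05,Fa07}. Elliptic chains were used by Welters \cite{We}, and Weierstrass tails in \cite{EH89}. We describe line bundles on twice marked curves by permutations, following Pflueger \cite{Pf}. The induction on tableaux in \S\ref{S:prim} is modelled on that of Okounkov and Vershik \cite{OV}.

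In \S\ref{S:rel} we introduce Petri relations, and in \S\ref{S:chains} their limits on chains. Nodal curves and the inductive step are treated in \S\ref{S:nodal}. The low genus analysis occupies \S\ref{S:low}, and it is applied in \S\ref{S:prim}. Theorems \ref{T:list} and \ref{T:main} are proved in \S\ref{S:list} and \S\ref{S:main}.

\section{Petri relations}\label{S:rel}

Throughout, \emph{general} means outside a countable union of proper closed subsets. We pass to \'etale charts of moduli stacks whenever universal families are needed.

A \emph{relation} on $C$ is a pair $(L,\xi)$, where $\xi=\sum s_i\otimes t_i\in H^0(L)\otimes H^0(KL^{-1})$ is a non-zero element of $\ker(\mu_0)$, taken up to scalars. Its \emph{rank} is that of the tensor $\xi$, and is at least two. Exchanging the factors gives the \emph{transposed} relation. We also regard $\xi$ as a section $\xi(z_1,z_2)$ of $L\boxtimes KL^{-1}$ vanishing on the diagonal, and we put
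\[
Q(\xi)=\sum t_i\,ds_i\in H^0(K^2).
\]
If $|L|$ is a base point free pencil with basis $s_1,s_2$, the pencil trick gives
\begin{equation}\label{E:pencil}
\xi=s_1\otimes\beta s_2-s_2\otimes\beta s_1,\qquad \beta\in H^0(KL^{-2}).
\end{equation}

Near $(C,L)$ in the universal Picard variety, cohomology is computed by an $h^1\times h^0$ matrix $M$ vanishing at $(C,L)$. For any tensor $\xi$, the differential of $\langle\xi,M\rangle$ along $\Pic(C)$ is $\mu_0(\xi)$. When this is zero, the full differential is the pullback of the covector $\pm Q(\xi)$ on $\M_g$ (\cite{ACG}, Ch.~XXI).

By a \emph{family} we shall always mean an irreducible closed variety $Z$ of triples $(C,L,\xi)$, of dimension $3g-4$, whose image in $\M_g$ is a divisor. Its invariants $h^0$, $h^1$, $\chi=h^0-h^1$ and its rank are those of a general member. Every divisor contained in $P_g$ is the image of a family. We shall use the following known results.

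\begin{theorem}\label{T:EH}
Let $2\le a\le b$, $r=a-1$ and $n=g-1+a-b$.
\begin{itemize}
\item[(i)] If $ab\ge g+2$, the curves with a $g^r_n$ have codimension at least two \cite{EH89}.
\item[(ii)] If $ab=g+1$, they form an irreducible divisor, which is dominated by exactly one component of the universal variety of $g^r_n$'s \cite{EH89,St}.
\item[(iii)] The divisors in (ii) are distinct for distinct pairs $(a,b)$ \cite{CKK}.
\end{itemize}
\end{theorem}

On a twice marked curve $(Y,q,p)$ we allow the $s_i$ and $t_i$ to have poles at $q$ and $p$. At either point, choose a coordinate and a trivialization of $L$, and write $\xi=\sum c_{kl}z_1^kz_2^l\,dz_2$. The \emph{order} of $\xi$ is the least $k+l$ with $c_{kl}\neq0$. We call $\xi$ \emph{admissible} if $\ord_q\xi\ge-2$ and $\ord_p\xi\ge0$. Its parts of degree $-2$ at $q$ and of degree $0$ at $p$ are then
\[
\sum_e\xi^-_e\,(z_2/z_1)^e\,z_2^{-2}dz_2\qquad\mbox{and}\qquad\sum_e\xi^+_e\,(z_1/z_2)^e\,dz_2 .
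\]
The vectors $\xi^-$ and $\xi^+$, each defined up to a scalar, are the \emph{incoming} and the \emph{outgoing form}. Each has sum zero, because $\xi$ vanishes on the diagonal. The number of non-zero entries of each is at most the rank of $\xi$.

Suppose that $\deg L$ is the genus of $Y$, and put $L_e=L(-ep+(e-1)q)$. By Riemann-Roch there is a permutation $w$ of $\Z$ such that
\[
h^0(L(-ip+jq))=\#\{k\le j: w(k)\ge i\}.
\]
The sections of $L$ and of $KL^{-1}$ with poles at the marked points have bases $\sigma_k$ and $\tau_k$, whose orders at $(q,p)$ are $(-k,w(k))$ and $(k-1,-w(k)-1)$ respectively. We take them with leading coefficient $1$ at $q$. Comparing orders, an admissible relation with $I=\Supp(\xi^-)$ is
\begin{equation}\label{E:exp}
\xi=\sum_{e\in I}\xi^-_e\,\sigma_e\otimes\tau_{e-1}+\sum_{k<l,\ w(k)>w(l)}\gamma_{kl}\,\sigma_k\otimes\tau_l ,
\end{equation}
and $w(e-1)<w(e)$ for all $e\in I$. The entry $\xi^+_e$ comes from the term with $w(k)=e$ and $w(l)=e-1$.

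We say that $e$ \emph{occurs} in $w$ if $h^0(L_e)>0$, that is, if $w$ does not preserve $\{k<e\}$. Let $\epsilon_c$ be the transposition of $c-1$ and $c$, and put
\[
I*c=(I\setminus\{c-1,c+1\})\cup\{c\}.
\]
From (\ref{E:exp}) we read:
\begin{equation}\label{E:supp}
\begin{array}{l}
\mbox{if $\xi^+_e\ne0$, then $e\in I$ or $e$ occurs in $w$;}\\
\mbox{if $w=\epsilon_c$, then $\Supp(\xi^+)\subset I*c$.}
\end{array}
\end{equation}

\begin{lemma}\label{L:ell}
Let $E$ be an elliptic curve with origin $q$, let $p=\eta$ be a non-torsion point, and let $(\O(u),\xi)$ be an admissible relation. Then $\xi^-\ne0$, and:
\begin{itemize}
\item[(i)] if $u\notin\Z\eta$, then $\sum\xi^-_e\wp(u-e\eta)=0$ and $\xi^+\ne0$;
\item[(ii)] if $u=c\eta$, then $c\notin I$ and $\xi^+_e=\big(\wp(\eta)-\wp((c-e)\eta)\big)\xi^-_e$ for $e\ne c$;
\item[(iii)] if $I=\{-1,1\}$, then $Q(\xi)\neq0$, and $Q(\xi)$ up to scalars determines $\wp(u)$.
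\end{itemize}
\end{lemma}

\proof We have $w=1$ in case (i) and $w=\epsilon_c$ in case (ii). The second sum in (\ref{E:exp}) has at most one term, so $\xi^-\ne0$. For $e\in I$ we have $\sigma_e\tau_{e-1}=(\wp(z)-\wp(u-e\eta))dz$, which gives (i) and (ii). In (iii), $Q(\xi)$ agrees with $z^{-2}dz\cdot d\log(\sigma_1/\sigma_{-1})$ up to a simple pole at $q$. The divisor of $\sigma_1/\sigma_{-1}$ is $(u-\eta)-(u+\eta)+2p-2q$, whence
\[
-Q(\xi)=\Big(2z^{-3}+\frac{\wp'(\eta)}{\wp(u)-\wp(\eta)}\,z^{-2}+\cdots\Big)dz^2 .
\]
\qed

\section{Chains of curves}\label{S:chains}

A \emph{chain} is a curve $X=Y_0\cup\dots\cup Y_m$ obtained from integral curves by gluing a smooth point $p\in Y_{i-1}$ to a smooth point $q\in Y_i$. We allow one of the components to have one node.

Let relations on smooth curves degenerate to $X$ along a one-parameter family. After a base change, $L$ extends to a torsion free sheaf which is invertible at the separating nodes. We twist it so that it has degree $p_a(Y_0)-1$ on $Y_0$ and $p_a(Y_i)$ on $Y_i$ for $0<i<m$. On $Y_m$ we choose an auxiliary general point $p$, and we bring the degree to $p_a(Y_m)$ by twisting with $-\chi p$. Suitably rescaled, $\xi$ tends on each $Y_i$ to a relation with bounded poles at the separating nodes. This is its \emph{aspect} on $Y_i$. Relations on twice marked curves degenerate in the same way, with degree $p_a$ on all the components.

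\begin{lemma}\label{L:neck}
Let $\xi_Y$ and $\xi_{Y'}$ be the aspects on two consecutive components.
\begin{itemize}
\item[(i)] $\ord_p\xi_Y+\ord_q\xi_{Y'}\ge-2$. If these orders are $0$ and $-2$, then $\xi_Y^+$ is proportional to $\xi^-_{Y'}$.
\item[(ii)] Suppose that the degenerating relations have no poles. If $\xi_{Y'}=\sum s_i\otimes t_i$ is an expression of minimal length, then $\res_q(s_it_j)=0$ for all $i,j$.
\end{itemize}
\end{lemma}

\proof Let $zz'=\delta$ be an equation of the family at the node, and expand $\xi=\sum c_{kl}z_1^kz_2^l\,dz_2$ on the annulus. The aspect $\xi_Y$ consists of the terms for which $c_{kl}$ has least valuation. The aspect $\xi_{Y'}$ consists of those for which $c_{kl}\delta^{k+l}$ has least valuation. The latter terms have $k+l\le\ord_p\xi_Y$, and their order at $q$ is $-2-k-l$. If one of them has $k+l=\ord_p\xi_Y$, the two aspects have the same terms of that degree. This proves (i). For (ii), a holomorphic differential has period zero along a separating cycle. \qed

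Part (i) of the next lemma is a form of the twice marked Petri theorem \cite{COP,Pf,Te21}.

\begin{lemma}\label{L:petri}
Let $(Y,q,p)$ be general of positive genus.
\begin{itemize}
\item[(i)] A relation of order $\ge0$ at $p$ has order $\le-2$ at $q$.
\item[(ii)] Only finitely many admissible relations with bounded poles have a multiple of a given vector as their incoming form.
\end{itemize}
\end{lemma}

\proof (i) In genus one this is Lemma \ref{L:ell}. In general, degenerate to a general elliptic chain, and apply the case of genus one and Lemma \ref{L:neck} alternately, starting from $p$. The first aspect has order $\le-2$ at $q$, and orders can only increase under specialization.

(ii) These relations form a closed subset of the bundle of lines in a tensor product of two Picard bundles. The duals of Picard bundles are ample (\cite{ACGH}, Ch.~VII), so $\O(1)$ is ample on this subset. By (i), the incoming form is a nowhere vanishing section of $\O(1)$. \qed

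\begin{lemma}\label{L:tail}
Let $(C,p)$ carry a relation with poles only at $p$, of order $\ge0$.
\begin{itemize}
\item[(i)] If $C$ has genus two, then $p$ is a Weierstrass point. With $\deg L=1$ the relation is unique, and it has $L=\O(p)$, $\Supp(\xi^+)=\{-1,1\}$ and $Q(\xi)\ne0$.
\item[(ii)] If $C$ is a plane quartic, then $p$ is a flex or lies on a bitangent.
\end{itemize}
\end{lemma}

\proof Twist at $p$ so that $\chi(L)=0$. Then $h^0(L)\le1$. In a term of order $\ge0$ one of the two factors is regular. Hence $\xi=s_0\otimes t-s\otimes t_0$, where $s_0$ and $t_0$ span $H^0(L)$ and $H^0(KL^{-1})$. The function $s/s_0=t/t_0$ is not constant, so $s$ and $t$ have poles, and therefore $s_0$ and $t_0$ vanish at $p$. In genus two this gives $K=\O(2p)$ and (i). In genus three let $p+x$ and $p+y$ be the divisors of $s_0$ and $t_0$. If $p$ is not a flex, the polar divisor of $s/s_0$ is bounded both by $2p+x$ and by $2p+y$. Thus $x=y$. \qed

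Let $Z$ be a family. Over the universal deformation of a stable chain $X$, the sheaves considered above are parametrized by a proper relative compactified Jacobian \cite{Es}. Each aspect is determined by the values of $\xi$ at finitely many pairs of sections, hence by a point of a projective bundle. Let $\overline Z$ be the closure of $Z$ in the product of these bundles. Its points are the \emph{limits} of $Z$. By properness, limits can always be specialized further.

A \emph{standard chain} is a chain $T\cup Y_1\cup\dots\cup Y_m$ in which $T$ has genus two and is attached at a Weierstrass point, all other moduli being general. By Lemmas \ref{L:neck} and \ref{L:petri}, the aspects of a limit on such a chain have order $\ge0$ at $p$ and $\le-2$ at $q$. We say that $Y_j$ is \emph{reached} if all the preceding aspects have order exactly $0$ at $p$. The aspect on $Y_j$ is then admissible, and its incoming form is the preceding outgoing form. The component $Y_1$ is always reached.

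Take as coordinates on the deformation space of $X$ the moduli of the pointed components and the smoothing parameters of the nodes. Forgetting the position of $p$ on $T$ defines a map $\pi:\overline Z\to\C^{3g-4}$ near the fibre over $X$.

\begin{lemma}\label{L:open}
Let $o$ be a limit on a standard chain $X$, and let $F$ be its connected component in the set of limits on $X$. The aspects on the reached components are constant along $F$, and $\pi$ maps every neighbourhood of $F$ onto a neighbourhood of the origin. If all the $Y_j$ are reached, then $F=\{o\}$ and $\pi$ is finite at $o$.
\end{lemma}

\proof Constancy follows by induction along the chain from Lemmas \ref{L:tail}(i), \ref{L:neck}(i) and \ref{L:petri}(ii). Near $F$ the aspect on $Y_1$ has order $\le-2$ at $q$, so no limit is left if we move only the point $p$ on $T$. Thus $F$ is a connected component of a fibre of $\pi$. The Stein factorization of $\overline Z$ over the deformation space has pure dimension $3g-4$, and $F$ gives a point of it which is isolated in its fibre over $\C^{3g-4}$. The induced map is therefore finite and open there. \qed

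Consequently, given any set of nodes of $X$ not lying on $T$, some point of $F$ is a specialization of a limit on the standard chain in which these nodes are smoothed. We shall simply say that we \emph{smooth} these nodes.

\begin{prop}\label{P:W}
Every family has a limit on a standard chain $T\cup Y$.
\end{prop}

\proof For $g=3$ the only family is that of the hyperelliptic pencils, and the claim is clear. Let $g\ge4$. The image $D$ of the family has class $k\lambda$ on $\M_g$ with $k>0$, and $\lambda,\psi$ are independent on $\M_{3,1}$ \cite{AC}. Attach a fixed general curve $Y'$ of genus $g-3$ to the curves of $\M_{3,1}$. The class of $\overline D$ pulls back to $k\lambda+k'\psi\ne0$, so the inverse image of $\overline D$ contains a divisor of $\M_{3,1}$. By Lemma \ref{L:tail}(ii), this is the hyperelliptic divisor, the divisor of flexes or the divisor of points on bitangents. These three are irreducible, and their closures have classes
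\[
9\lambda-\delta_0-3\delta_1-3\delta_2,\qquad 6\psi-\lambda-3\delta_1-\delta_2,\qquad 7\lambda+14\psi-\delta_0-9\delta_1-5\delta_2
\]
(see \cite{Cu,ChT}); here the marked point lies on the component of genus $i$ in $\delta_i$. The coefficient of $\delta_1$ is never zero. So, on attaching a general twice marked elliptic curve $E$, each class pulls back to a non-zero multiple of $\psi$ on $\M_{2,1}$. By Lemma \ref{L:tail}(i), $\overline D$ contains a standard chain $T\cup E\cup Y'$. Now smooth the second node. \qed

\begin{corollary}\label{C:finite}
Let $C$ be a general curve of a divisor $D\subset P_g$. For every relation on $C$, the differential $Q(\xi)$ spans the conormal line of $D$. The curve $C$ has finitely many relations, the kernels of its Petri maps have dimension at most one, and $\mathrm{End}(JC)=\Z$.
\end{corollary}

\proof On any family $Q(\xi)\neq0$, because this holds for the aspect on $T$. It is conormal to $D$ because $M$ vanishes along the family near a general point. These properties hold for all the relations on the geometric generic curve of $D$, hence for those on $C$. So $Q$ trivializes the ample bundle $\O(1)$ on the projective variety of relations on $C$, and this variety is finite. Finally, $\mathrm{End}(JC)$ embeds in $\mathrm{End}(JT\times JY)=\Z^2$. If it had rank two, $JC$ would have an abelian subvariety specializing to $JT$, hence principally polarized. This is impossible in a Jacobian. \qed

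\section{Nodal curves}\label{S:nodal}

Let $X=\Gamma/(x\sim y)$, with normalization $\nu:\Gamma\to X$. A non-invertible torsion free sheaf of rank one on $X$ is of the form $\nu_*L'$, and a relation for it is the same thing as a relation $(L',\xi')$ on $\Gamma$ (compare \cite{BS}, \S7).

At $\nu_*L'$ the relative compactified Jacobian is nonsingular. It has coordinates $(\mathbf m,\ell,\alpha_1,\alpha_2)$, where $\mathbf m$ are the moduli of $(\Gamma,x,y)$, $\ell$ are coordinates on $\Pic(\Gamma)$, and $\delta=\alpha_1\alpha_2$ is the smoothing parameter. The non-invertible sheaves are given by $\alpha_1=\alpha_2=0$. Along the $\alpha_1$-axis, the sheaf consists of the sections of $L'(x)$ such that $s(x)=\alpha_1s(y)$ in fixed trivializations. Along the $\alpha_2$-axis the roles of $x$ and $y$ are exchanged.

\begin{lemma}\label{L:bdry}
Suppose that relations for invertible sheaves on nodal curves tend to $(\nu_*L',\xi')$. Then, up to exchanging $x$ and $y$, we have $\xi'(y,x)=0$. If these relations are of the form (\ref{E:pencil}), then so is $\xi'$, with a regular section $\beta'$ vanishing at $x$.
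\end{lemma}

\proof We may assume that $\alpha_2=0$. The residue of $\sum s_it_i=0$ at $x$ is $\alpha_1\sum s_i(y)\res_x(t_i)$. Divide by $\alpha_1$ and pass to the limit. For the second statement, $\res_y\beta=-\alpha_1^2\res_x\beta$. So the limit of $\beta$ is a section of $K(x)\otimes L'(x)^{-2}=KL'^{-2}(-x)$. \qed

The first statement is local at the node, and applies equally to aspects.

\begin{definition}\label{D:desc}
A family $Z$ of genus $g$ \emph{descends} to a family $Z'$ of genus $g-1$ if it has a limit $(\Gamma/(x\sim y),\nu_*L',\xi')$, where $(\Gamma,L',\xi')$ is general in $Z'$ and one of the following holds:
\begin{itemize}
\item[(a)] $(x,y)$ is general in $\Gamma\times\Gamma$;
\item[(b)] $(x,y)$ is general on a curve in $\Gamma\times\Gamma$, and the limit is approached by limits of $Z$ with invertible sheaves on nodal curves.
\end{itemize}
\end{definition}

In this situation $Z'$ has the same $\chi$ as $Z$, its $h^0$ is at least that of $Z$, and its rank is at most that of $Z$. Descent can be detected on chains.

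\begin{lemma}\label{L:detect}
Let $X=T\cup Y_1\cup\dots\cup Y_m$ be a standard chain, except that $Y_{m-1}=\widetilde Y/(x\sim y)$ is nodal. Let $o$ be a limit of $Z$ on $X$ with orders $(0,-2)$ at all separating nodes. Suppose that its aspect on $Y_{m-1}$ is of the form $(\nu_*L',\xi')$, and is isolated among the admissible relations with bounded poles and the same incoming form. If $\xi'(x,y)\xi'(y,x)\ne0$, or if $(\widetilde Y,q,p)$ is general of genus one, then $Z$ descends.
\end{lemma}

\proof The proof of Lemma \ref{L:open} shows that $\pi$ is finite and open at $o$. Let $\Pi$ be the germ $\overline Z\cap\{\alpha_1=\alpha_2=0\}$. Its dimension is $3g-5$ or $3g-6$.

In the first case $\pi(\Pi)=\{\delta=0\}$. We get $3g-5$ moduli of triples $(\Gamma,x,y)$, with $\Gamma$ smooth and in $P_{g-1}$. This is case (a) of the definition. By Lemma \ref{L:bdry}, it occurs whenever $\xi'(x,y)\xi'(y,x)\ne0$.

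Let now $\dim\Pi=3g-6$ and let $\widetilde Y$ have genus one. Suppose that at a general point of $\Pi$ the partial normalization $\Gamma$ is smooth and moves in a divisor. Then we are in case (b), because $\Gamma$ has finitely many relations. Otherwise, either another node persists, and $\pi(\Pi)$ contains the locus where these two nodes persist; or $\Gamma$ has at most $3g-8$ moduli. In both cases $\Pi$ contains limits on all the nearby chains obtained by moving only $x$ and $y$ on $\widetilde Y$. Their aspect on $\widetilde Y$ is still $\xi'$, by Lemma \ref{L:petri}(ii). For general $x,y$ we have $\xi'(x,y)\xi'(y,x)\ne0$, and we are back in the first case. \qed

Call a family \emph{regular} if its rank is $h^0\le h^1$, and if at a general member the $h^0h^1+g$ equations
\[
M=0,\qquad d_{\Pic}\langle\xi,M\rangle=0
\]
in the variables $(C,L,\xi)$ have independent differentials.

\begin{prop}\label{P:plus}
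Let $Z'$ be a regular family of genus $g-1$. There is a regular family $Z'^+$ of genus $g$, with the same $h^0$ and $h^1$, which has the following property. If $(\Gamma,L',\xi')\in Z'$ is general and $\xi'(x,y)$, $\xi'(y,x)$ are not both zero, then $(\Gamma/(x\sim y),\nu_*L',\xi')$ is a limit of $Z'^+$ and of no other family.
\end{prop}

\proof Let $M$ compute cohomology near $\nu_*L'$, and put $f=\langle\xi,M\rangle$. A nearby relation on a smooth curve has rank $h^0(L')$, so it satisfies
\begin{equation}\label{E:local}
M=0,\qquad \frac{\partial f}{\partial\ell}=0,\qquad \alpha_1\frac{\partial f}{\partial\alpha_1}-\alpha_2\frac{\partial f}{\partial\alpha_2}=0 .
\end{equation}
Conversely, solutions with $\delta\neq0$ are relations. The first two groups of equations have independent differentials on $\alpha_1=\alpha_2=0$, because $Z'$ is regular.

To deform $s\in H^0(L')$ to first order along the $\alpha_1$-axis, one needs a section of $L'(x)$ with polar part $s(y)$. The obstruction, paired with $t\in H^0(KL'^{-1})$, is $s(y)t(x)$. So at our point the derivatives $\partial f/\partial\alpha_1$ and $\partial f/\partial\alpha_2$ are non-zero multiples of $\xi'(y,x)$ and $\xi'(x,y)$. The differential of the last equation is therefore a non-zero combination of $d\alpha_1$ and $d\alpha_2$, and (\ref{E:local}) defines a nonsingular germ of dimension $3g-4$.

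For general $(x,y)$ this germ is not contained in $\delta=0$. Its fibre over the nodal curve lies in $\alpha_1=\alpha_2=0$, so it is finite. Thus the germ belongs to the closure of a regular family. The points under consideration form an irreducible set, along which the solution space is nonsingular. Hence the family is the same for all of them. \qed

\section{Components of genus one and two}\label{S:low}

\emph{In this section and in the next, $Z$ is a family of genus $g\ge4$ which does not descend.}

Consider a limit on a standard chain $T\cup E_1\cup\dots\cup E_j\cup\cdots$ with the $E_i$ elliptic. We say that it \emph{begins with the word} $c_1\dots c_j$ if $u_i=c_i\eta_i$ for $i\le j$, in the notation of Lemma \ref{L:ell}. Put
\[
I_0=\{-1,1\},\qquad I_i=I_{i-1}*c_i .
\]
An integer $c$ is \emph{central} for $I$ if $I=\{c-m,c+m\}$ for some $m$. A word is \emph{good} if it begins a limit of $Z$ and no $c_i$ is central for $I_{i-1}$. For a good word $c_i\notin I_{i-1}$, so any two elements of $I_i$ differ by at least two.

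\begin{lemma}\label{L:generic}
If a limit begins with a good word $c_1\dots c_j$, the outgoing form on $E_j$ is a general vector of sum zero with support $I_j$. In particular the next component is reached.
\end{lemma}

\proof We use induction and Lemma \ref{L:ell}(ii). Put $c=c_j$ and $f_e=\wp(\eta)-\wp((c-e)\eta)$, which vanishes only for $e=c\pm1$. If $I_{j-1}$ contains $c-1$ or $c+1$, the remaining entries $\xi^-_e$ are independent, and there is at least one. Otherwise $(\xi^+_e)_{e\in I_{j-1}}$ is general in the hyperplane $\sum\xi^+_e/f_e=0$. This hyperplane moves with $\eta$, because the numbers $|c-e|$ are not all equal. \qed

\begin{prop}\label{P:letter}
If in a limit a good word is followed by an elliptic component $E$, then $u\in\Z\eta$ on $E$.
\end{prop}

\proof We use induction on the length of the word. Suppose that $u\notin\Z\eta$. Then $\xi^+\ne0$, so $E$ is not the last component. Smooth the later nodes, so that $E$ is followed by a single component. By induction this does not change the word.

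Let $(E,\eta)$ vary, the other components being fixed. Then $u$ describes a component, dominating $\M_{1,2}$, of the locus
\begin{equation}\label{E:crit}
\sum_{e\in I}\xi^-_e\,\wp(u-e\eta)=0,
\end{equation}
and this component is not of the form $u=c\eta$. We claim that its closure contains the singular point of a nodal cubic with general $\eta$.

Some branch of (\ref{E:crit}) has this property. Indeed the function in (\ref{E:crit}) has degree $2|I|$. On the nodal cubic it becomes, in multiplicative coordinates,
\[
\sum_{e\in I}\xi^-_e\,\frac{u\eta^{-e}}{(1-u\eta^{-e})^2},
\]
which has the same degree and vanishes at $0$ and at $\infty$. If $I=\{e,e'\}$, the equation is $2u=(e+e')\eta$, and its solutions outside $\Z\eta$ are permuted transitively by monodromy. If $|I|\ge3$, the values $\wp(u-e\eta)$ are never all equal. The variety of solutions $(E,\eta,u,\xi^-)$ is then fibred in hyperplanes, hence irreducible. As $\xi^-$ is general, the components of (\ref{E:crit}) are conjugate under the monodromy in $\xi^-$, and they all have the property. The claim follows.

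We obtain a limit whose sheaf is not invertible on the nodal cubic. An admissible relation on $(\mathbb P^1,\infty,0)$ is homogeneous, so the aspect there is $\xi'=\sum\xi^-_e(z_1/z_2)^edz_2$. As $x/y$ is general, $\xi'(x,y)\xi'(y,x)\ne0$. The aspect is isolated by Lemma \ref{L:bdry}, and $Z$ descends by Lemma \ref{L:detect}. This is a contradiction. \qed

It follows that smoothing later nodes never changes a good initial word.

Let $L$ be a line bundle of degree two on the general curve $(B,q,p)$ of genus two, depending algebraically, in a finitely-valued way, on the point of $\M_{2,2}$. When $B$ degenerates to a general elliptic chain $E'\cup E$, with $q\in E'$ and $p\in E$, the conjugates of $L$ tend to pairs $(u',u)$. We call these the \emph{specializations} of $L$, and we write $(c,v)$ for $(c\eta',v\eta)$. By semicontinuity, if $e$ occurs in $w$, then every specialization has $u'=e\eta'$ or $u=e\eta$. By Lemma \ref{L:petri}(i), $w$ has at most two inversions.

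\begin{lemma}\label{L:abel}
If $|v-c|\ge2$ and one of $c,v$ occurs in $w$, then $(c,v)$ is not the only specialization of $L$.
\end{lemma}

\proof Suppose that it is. Exchanging $p$ and $q$ if necessary, we may assume that $L_c=\O(x)$. Put $m=v-c$, and take the node as the origin of $E$. All the conjugates of $x$ tend to $m\eta\in E$. The Picard group of the generic twice marked curve is rationally generated by $K,p,q$ \cite{AC}. So some multiple $A$ of the sum of the conjugates is a combination of these classes. Restriction to $E'$ shows that $q$ does not appear. Hence there is a function $f$ with divisor $A-k_1p-k_2\bar p$, where $p+\bar p$ is the divisor of a holomorphic differential $\omega$.

After rescaling, $\omega$ tends on $E$ to $(\wp(z)-\wp(\eta))dz$, and $\bar p$ tends to $-\eta$. Thus $f$, rescaled, is regular and non-zero along $E'$. By Stokes' theorem $f\omega$ has period zero along the vanishing cycle. In the limit this says that $f|_E$ has zero derivative at the origin. Its divisor is $k(m\eta)-k_1(\eta)-k_2(-\eta)$ with $k>0$, and $km=k_1-k_2$ by Abel's theorem. Its logarithmic derivative at the origin is $k\,(m\zeta(\eta)-\zeta(m\eta))$. This function of $\eta$ has poles at the non-zero $m$-torsion points, so it is not zero. \qed

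Consider now a limit of $Z$ in which a good word is followed by a component $B$ of genus two. By Lemma \ref{L:petri}(ii), the preceding discussion applies to its aspect $(L,\xi)$. Every specialization comes from a limit of $Z$, and therefore has $u'\in\Z\eta'$ by Proposition \ref{P:letter}.

\begin{lemma}\label{L:two}
In this situation, put $I=\Supp(\xi^-)$.
\begin{itemize}
\item[(i)] No $L_e$ is a theta characteristic.
\item[(ii)] If $w=1$, then $|I|\ge3$ and $\xi^+$ is proportional to $\xi^-$.
\item[(iii)] If $v\in I$, $|v-c|=1$ and $w=\epsilon_v\circ\epsilon_c$, then $\xi^+_c\ne0$ and $\xi^+_{c-1}=\xi^+_{c+1}=0$.
\end{itemize}
\end{lemma}

\proof (i) Theta characteristics of the same parity are conjugate. For each parity, one of them specializes to a non-zero point of order two on $E'$.

(ii) Here $\xi^+\neq0$, so $B$ is not the last component. Suppose first that $I=\{e,e'\}$, with $m=e'-e\ge2$. We may assume that $B$ is followed by a single component. The relation says that $\sigma_e\tau_{e-1}=\sigma_{e'}\tau_{e'-1}$ in $H^0(K(2q))$, and each of the four factors has a divisor of zeros of degree two. If $\sigma_e$ and $\sigma_{e'}$ have no common zero, then $L_eL_{e'}=K$ and $2u'=(e+e')\eta'$. This is excluded by Proposition \ref{P:letter} if $m$ is odd, and by (i) if $m$ is even. Therefore
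\begin{equation}\label{E:base}
L_e(q)=\O(x_1+x_3),\qquad x_1-x_2\sim m(p-q),\qquad x_1+x_2+x_3+x_4\in|K(2q)| .
\end{equation}
The middle equation has two solutions, $(x_1,x_2)$ and $(\bar x_2,\bar x_1)$. They are conjugate over $\M_{2,2}$, by Lemma \ref{L:abel} applied to $\O(x_1+q)$, in whose permutation $0$ and $m$ occur.

We construct a degeneration of (\ref{E:base}). On a general elliptic curve $(E,0,\eta)$ choose $x_1\notin\Z\eta$ with $2x_1=m\eta$, and put $x_2=-x_1$. The function with divisor $(x_1)-(x_2)-mp+mq$ has degree at least three. Choose $x\ne\pm y$ in a general fibre of it, and let $B_0=E/(x\sim y)$. Then $x_1-x_2\sim m(p-q)$ on $B_0$. The difference map of $B_0$ is quasi-finite off the diagonal, so this solution is isolated and extends to all nearby curves. Since $\wp(x)\ne\wp(y)$, the only section of $\omega_{B_0}(2q)$ vanishing at $x_1$ and $x_2$ is $(\wp(z)-\wp(x_1))dz$. Its other zeros are at the node. So $x_3$ tends to the node, and $Z$ has a limit with sheaf $\nu_*\O(u)$ on $B_0$, where $u=x_1+e\eta\notin\Z\eta$. By Lemma \ref{L:ell}, both forms of this aspect are non-zero.

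This aspect is isolated. Among non-invertible sheaves this follows from Lemma \ref{L:petri}(ii). For a nearby invertible sheaf on $B_0$, no integer in the range allowed by the bound on poles occurs in $w$, so the relation is again $\sigma_e\tau_{e-1}=\sigma_{e'}\tau_{e'-1}$. Each factor has one zero near $x_1$ or $x_2$, so its other zero is a smooth point too. We get the same two cases as above. The first concerns only finitely many sheaves. In the second, $\sigma_e\tau_{e-1}$ vanishes exactly at $x_1$ and $x_2$, hence at the node, which is impossible. Lemma \ref{L:detect} now shows that $Z$ descends, a contradiction.

So $|I|\ge3$. Let $\xi^-$ vary as well, in the projective space $\mathbb P$ of vectors of sum zero supported in $I$. Then $(B,q,p,\xi^-,L)$ describes an irreducible variety $\mathcal V$, generically finite over $\M_{2,2}\times\mathbb P$. Suppose that $L$ depends on $\xi^-$. For fixed general $B$ it then sweeps out at least a curve in the Jacobian, whose class is a multiple of the theta divisor. The limit of this curve in $E'\times E$ dominates $E'$. So the fibre of $\overline{\mathcal V}$ over $E'\cup E$ has a component, of dimension $\dim\mathbb P$, on which $u'$ is not constant.

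On this component $(u',\xi^-)$ satisfies (\ref{E:crit}), and determines $u$ up to finitely many choices, by Lemmas \ref{L:ell}(i) and \ref{L:petri}(ii). Hence the component dominates the irreducible hypersurface (\ref{E:crit}) of $E'\times\mathbb P$. Thus for general $\xi^-$ some component of the fibre of $\mathcal V$ over $\xi^-$ has a specialization with $u'\notin\Z\eta'$. These components are conjugate, so they all have one, a contradiction.

Therefore the same $L$ carries a relation for every $\xi^-\in\mathbb P$. By (\ref{E:exp}) the differentials $\sigma_e\tau_{e-1}$, $e\in I$, are all equal. Evaluating at $p$ gives the claim.

(iii) By transposition we may assume that $c=v+1$. Then $w$ sends $v-1,v,v+1$ to $v,v+1,v-1$. By (\ref{E:exp}), $\xi^+_{c}$ is a non-zero multiple of $\xi^-_v$, the entry $\xi^+_{c+1}$ vanishes, and $\xi^+_{c-1}$ is a multiple of $\gamma_{v-1,v+1}$. For $k\ne l$, the residue of $\sigma_k\tau_l$ at $q$ can be non-zero only if $l<k$ and $w(l)>w(k)$. In that case we are free to correct $\tau_l$ by a multiple of $\tau_k$. So we may take the two bases dual for the residue pairing. By Lemma \ref{L:neck}(ii), the matrix of $\xi$ then has square zero. The entry $(v,v+1)$ of its square is $\xi^-_v\gamma_{v-1,v+1}$. \qed

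\section{The families which do not descend}\label{S:prim}

The box in row $i$ and column $j$ of a Young diagram has \emph{content} $j-i$. The corners of the diagram $\kappa_0=(2,1)$ have contents $I_0$. If the corners of a diagram have contents $I$, and we add a box of content $c$, the new corners have contents $I*c$.

\begin{prop}\label{P:tableau}
Let $j\le g-4$, and let a limit begin with $c_1\dots c_jv$, where $c_1\dots c_j$ is good. Then boxes of contents $c_1,\dots,c_j,v$ can be added to $\kappa_0$ in this order. If $j\ge1$ and $|v-c_j|\ge2$, some limit begins with $c_1\dots c_{j-1}vc_j$.
\end{prop}

\proof Let $j=0$. On $T$, sections of $L$ and of $KL^{-1}$ vanish at $p$ to order at most one. By the computation of Lemma \ref{L:neck}, their limits on $E_1$ have order at $q$ at least $-1$ and $-3$ respectively. If $v\ne0$, the term $\sigma_{v-1}\otimes\tau_v$ appears in the aspect, because $\xi^+_v\ne0$. So $|v|\le2$. Since $v\notin I_0$ we get $v\in\{0,\pm2\}$, as required.

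Let $j\ge1$, and put $c=c_j$, $I=I_{j-1}$, $I'=I*c$. We know that $v\notin I'$. If $|v-c|=1$ and $v\notin I$, then the box of content $v$ next to the last one can be added. In the remaining cases, smooth the node between $E_j$ and $E_{j+1}$. We get a component $B$ of genus two, whose aspect $(L,\xi)$ has the specialization $(c,v)$.

Suppose that $|v-c|=1$ and $v\in I$. Then $v$ is not central for $I'$, so $\xi^+_v\ne0$ by Lemma \ref{L:generic} and semicontinuity. Since $w(v-1)<w(v)$, the permutation $w$ is $1$, $\epsilon_c$ or $\epsilon_v\circ\epsilon_c$. The last two are excluded by (\ref{E:supp}) and Lemma \ref{L:two}(iii). So $|I|\ge3$ and $\xi^+$ is proportional to $\xi^-$. On specializing, the products
\[
\big(\wp(\eta')-\wp((c-e)\eta')\big)\big(\wp(\eta)-\wp((v-e)\eta)\big),\qquad e\in I\setminus\{v\},
\]
are equal and non-zero. For two distinct such $e,e'$ this forces $e+e'=2c=2v$, which is absurd.

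Suppose finally that $|v-c|\ge2$. It suffices to show that $(v,c)$ is a specialization. Indeed, by induction $v$ can then be added before $c$, hence also after it. Now $\xi^+_c\ne0$ and $c\notin I$, so $c$ occurs in $w$. By Lemma \ref{L:abel} there is a second specialization. If $v$ occurs in $w$, it must be $(v,c)$.

Assume then that $w=\epsilon_c$, so that $\Supp(\xi^+)\subset I'$. For every specialization $(c,v')$ the letter $v'$ must be central for $I'$, since otherwise $\xi^+_{v'}\ne0$. So $I'=\{c,d\}$ with $d=2v-c$, and by Proposition \ref{P:letter} the second specialization is of the form $(c',c)$ with $c'\ne c$. The set $I$ consists of $d$ and of one or both of $c\pm1$. It has no central integer, so the form at the node of $E'\cup E$ has support $I*c'$. If $|c'-c|\ge2$, then $\xi^+_{c'}\ne0$, although $c'\notin I'$. If $|c'-c|=1$, then $|I|=2$ and $I*c'=\{c-1,c+1,d\}$, so $\xi$ has rank at least three. But (\ref{E:exp}) has three terms, two of which have a common factor. Both cases are impossible. \qed

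\begin{prop}\label{P:long}
There is a good word of length $g-3$. It leads from $\kappa_0$ to a rectangle with $a$ rows and $b$ columns with its corner removed, where $ab=g+1$ and $a-b=\chi$.
\end{prop}

\proof Given a good word of length $j\le g-4$, we find a longer one. By Proposition \ref{P:letter} it can be followed by a letter $v$, and we are done unless $I_j=\{v-m,v+m\}$.

If $m\ge2$, then $j\ge1$ and $c_j=v\pm m$, so $c_1\dots c_{j-1}vc_j$ begins a limit. As we saw above, $I_{j-1}$ has no central integer. The set $I_{j-1}*v$ contains $v$ and $2v-c_j$, which lie on the same side of $c_j$. So the new word is good.

If $m=1$, write $I=I_j=\{c-1,c+1\}$, and take a limit in which the word is followed by a component $B$ of genus two. We are done unless all its specializations have first letter $c$. Assume this. By Lemma \ref{L:abel}, only $c$ and $c\pm1$ can occur in $w$. So $w$ is $1$, $\epsilon_c$ or $\epsilon_{c\pm1}\circ\epsilon_c$. The first case contradicts Lemma \ref{L:two}(ii). In the last, $\xi^+$ has exactly one non-zero entry by Lemma \ref{L:two}(iii), although its sum is zero. If $w=\epsilon_c$, write $L_c=\O(x)$ and $KL_c^{-1}=\O(\bar x)$. The relation reads
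\[
\sigma_{c+1}/\sigma_{c-1}+\gamma=\tau_{c-2}/\tau_c .
\]
This is a non-constant function whose polar divisor is bounded both by $2q+x$ and by $2q+\bar x$. As $q$ is not a Weierstrass point, $x=\bar x$. This contradicts Lemma \ref{L:two}(i).

After a good word of length $g-3$ there remains an elliptic tail. Its aspect has no pole at the auxiliary point $p$, so $\xi^+=0$. By Lemma \ref{L:ell}, $u=c\eta$ and $I_{g-3}=\{c-1,c+1\}$ for some $c$. The bundle depends on $p$ only through the twist by $-\chi p$, so $c=-\chi$. Finally, a diagram whose corners have contents $c\pm1$ is a rectangle deprived of its corner, of content $c$. Ours has $g$ boxes. \qed

The tableau describes the limit line bundle, which could have more sections than the general one. The rank of $\xi$ is semicontinuous in the other direction, and we use it to conclude.

\begin{theorem}\label{T:prim}
A family which does not descend satisfies $h^0h^1=g+1$, and its rank is $\min(h^0,h^1)$.
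\end{theorem}

\proof It suffices to show that the rank is at least $\min(a,b)$, with $a,b$ as above. Then $h^0\ge a$ and $h^1\ge b$, and equalities hold by Theorem \ref{T:EH}(i).

Let $\kappa_0\subset\dots\subset\kappa_{g-3}$ be the diagrams of the good word. The map $\pi$ is finite at the corresponding limit. Cutting $\overline Z$ successively by the smoothing parameters, we find limits on chains $C_j\cup E_{j+1}\cup\cdots$, with $C_j$ smooth of genus $j+2$ and $C_0=T$, each specializing to the preceding one. The aspect $\xi_j=\sum s_i\otimes t_i$ on $C_j$ has order $0$ at $p$, and its outgoing form is non-zero at $c_j$.

Let $F^k$ be the space of formal Laurent sections of $L$ at $p$ of order $\ge k$. The operator $s\mapsto\sum s_i\res_p(t_is)$ maps $F^k$ to $F^{k+1}$, and it has square zero by the residue theorem. Call an interval $[k,l]$ \emph{exact} for $\xi_j$ if the induced operator on $F^k/F^{l+1}$ has kernel equal to its image. If the outgoing form is non-zero at $e$, then $[e-1,e]$ is exact.

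\emph{Claim. If $[k,l]$ is exact for $\xi_{j-1}$, and $k$ and $l+1$ are different from $c_j$, then $[k,l]$ is exact for $\xi_j$.}

Take a degeneration of $(C_j,p)$ to $C_{j-1}\cup E_j$ over a discrete valuation ring, and let $\mathcal L$ be the extension of $L$. Let $\mathcal E$ be the Cartier divisor supported on $E_j$ which cuts out the node on $C_{j-1}$, and put $\mathcal L_k=\mathcal L(-k(p+\mathcal E))$. On the special fibre, the kernel of the restriction of $\mathcal L_k$ to $C_{j-1}$ is the bundle $L_k$ of $E_j$. This has no cohomology for $k\ne c_j$. So, for such $k$, the complex $R\Gamma(\mathcal L_k)$ reduces to $R\Gamma(C_{j-1},L(-kp))$, compatibly with the inclusions. Hence $H^0(\mathcal L_k/\mathcal L_{l+1})$ is free, and its two fibres are the spaces $F^k/F^{l+1}$ of $C_j$ and of $C_{j-1}$. For $N\gg0$, a multiple of $\xi_j$ is a map of free modules $H^1(\mathcal L_N)\to H^0(\mathcal L_{-N})$ which reduces to $\xi_{j-1}$. It defines an operator on $H^0(\mathcal L_{-N}/\mathcal L_N)$, and so on the subquotient $H^0(\mathcal L_k/\mathcal L_{l+1})$. Exactness is an open condition, and the Claim follows.

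To a diagram with rows of lengths $\kappa(1)\ge\kappa(2)\ge\cdots$ attach a sequence of parentheses indexed by $\Z$: closing ones at the positions $\kappa(i)-i$ for $i\ge1$, and opening ones elsewhere. We show by induction that $[k,l]$ is exact for $\xi_j$ whenever $(k,l)$ is a matched pair of $\kappa_j$. The pairs of $\kappa_0$ are $(-2,-1)$ and $(0,1)$, and Lemma \ref{L:tail}(i) applies. Adding a box of content $c$ changes ``$)($'' into ``$()$'' at the positions $c-1,c$. A pair of the new diagram is of one of three kinds:
\begin{itemize}
\item the pair $(c-1,c)$;
\item an old pair not involving $c-1$ or $c$;
\item a pair $(k,l)$ such that $(k,c-1)$ and $(c,l)$ were old pairs.
\end{itemize}
The first is exact because the outgoing form is non-zero at $c$. The others are exact by the Claim, since an extension of exact complexes is exact.

The intervals of the outermost pairs are disjoint. So the rank of $\xi_j$ is at least the number of pairs of $\kappa_j$. For $\kappa_{g-3}$ this number is $\min(a,b)$. \qed

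\section{Proof of Theorem \ref{T:list}}\label{S:list}

Let $2\le a\le b$. If $ab=g+1$, there is exactly one family $Z^{a,b}_g$ with $h^0=a$ and $h^1=b$, by Theorem \ref{T:EH} and Corollary \ref{C:finite}. It cannot descend, by Theorem \ref{T:EH}(i). So its rank is $a$, by Theorem \ref{T:prim} (or trivially if $g=3$). It is regular: the equations $M=0$ are independent because $Q(\xi)\ne0$, and the others are independent in $\xi$ because $\mu_0$ is onto. For $ab\le g$ we define inductively
\[
Z^{a,b}_g=(Z^{a,b}_{g-1})^+ .
\]
Let $D_g^{a,b}$ be the image of $Z^{a,b}_g$ in $\M_g$.

\begin{lemma}\label{L:reduced}
For a general member of $Z^{2,b}_g$ the pencil $|L|$ is base point free, and the section $\beta$ in (\ref{E:pencil}) has $2b-4$ distinct zeros.
\end{lemma}

\proof Both properties pass from $Z'$ to $Z'^+$, because $\nu_*L'$ is globally generated for general $x,y$. So let $g=2b-1$. There is no base point, by Theorem \ref{T:EH}(i). For $g>3$ take the word of Proposition \ref{P:long}. As the rank is two, each $I_j$ has two elements; let $\Sigma_j$ be their sum. Then $\Sigma_j-\Sigma_{j-1}=\pm1$. The limit of $\beta$ on $E_j$ is a section of a bundle of degree $-2$, of order $\Sigma_{j-1}-2$ at $q$ and $-\Sigma_j$ at $p$. So it has $\Sigma_j-\Sigma_{j-1}$ other zeros, that is, exactly one. There are $g-3=2b-4$ such components, and $\deg(KL^{-2})=2b-4$. \qed

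\begin{prop}\label{P:class}
For every $g\ge3$ the following statements hold.
\begin{itemize}
\item[(i)] Let $Z$ be a family with $\chi\le0$. Suppose that $h^0\ge3$, or that $h^0=2$ and $|L|$ is base point free. Then $Z$ is one of the $Z^{a,b}_g$.
\item[(ii)] The divisors $D^{a,b}_g$ are distinct.
\item[(iii)] For a general member of $Z^{a,b}_g$ with $a\ge3$, the section $\xi$ vanishes on no fibre of either projection of $C\times C$.
\end{itemize}
\end{prop}

\proof We use induction on $g$, the case $g=3$ being clear.

(i) If $Z$ does not descend, apply Theorem \ref{T:prim}. Otherwise let $Z'$ and $(\Gamma,L',\xi',x,y)$ be as in Definition \ref{D:desc}. We show that $Z'$ is one of the $Z^{a,b}_{g-1}$, and that $\xi'(x,y)$ and $\xi'(y,x)$ are not both zero. Then $Z=Z'^+$ by Proposition \ref{P:plus}.

Let $h^0=2$. Then $\xi'$ has rank two, so $h^0(L')=2$ by induction. It has the form (\ref{E:pencil}), with $\beta'$ regular away from $x$ and $y$. In fact $\beta'$ is regular at the base points of $|L'|$: in case (a) because $x,y$ are general, and in case (b) by Lemma \ref{L:bdry}. Removing the base divisor multiplies $\beta'$ by the square of its equation. By induction and Lemma \ref{L:reduced} the result has simple zeros. So there is no base point, and $Z'=Z^{2,b}_{g-1}$. In case (b) we may assume that $x$ is a zero of $\beta'$, so in both cases $y$ is general with respect to $x$. Hence $\xi'(x,y)\ne0$.

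Let $h^0\ge3$. Then $Z'=Z^{a,b}_{g-1}$ with $a\ge3$, by induction. Write the divisor of $\xi'$ as $\Delta+G$, where $\Delta$ is the diagonal. Since $Q(\xi')\ne0$, $G$ does not contain $\Delta$. It suffices to prove that $G$ is irreducible and not symmetric.

As $\mathrm{End}(J\Gamma)=\Z$, each component of $G$ belongs to a system $|(N_1\boxtimes N_2)(-k\Delta)|$. Put $d=\deg N_1+\deg N_2$. Intersecting with the fibres gives $d>2k$, and intersecting with $\Delta$ gives $d\ge-k\deg K_\Gamma$. Thus $d>0$ always, and $d\ge\deg K_\Gamma$ if $k<0$. The numbers $d$ add up to $\deg K_\Gamma$, and the numbers $k$ add up to $1$. So exactly one component has $k=1$, and the others have $k=0$. A component with $k=0$ is not a fibre, by (iii), so it moves in its linear system. Then the kernel of the Petri map of $L'$ has dimension greater than one, against Corollary \ref{C:finite}. Hence $G$ is irreducible. If it were symmetric, $L'$ would be a theta characteristic and the kernel would contain $\bigwedge^2H^0(L')$, which is again too large.

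(ii) By Theorem \ref{T:EH}(iii) we may assume that $Z=Z^{a,b}_g$, with $ab\le g$, and $\widehat Z=Z_g^{\hat a,\hat b}$ have the same image $D$. In the limits of $Z$ given by Proposition \ref{P:plus}, let $\Gamma$ tend to a standard chain $T\cup Y$, and let $x,y$ tend to general points of a rational curve inserted at its node. We get a limit on $T\cup E_0\cup Y$, where $E_0$ is a nodal cubic on which the sheaf is not invertible. As in the proof of Proposition \ref{P:letter}, $\pi$ is finite and open there. So we can deform $E_0$ to a general elliptic curve $E$. By Lemma \ref{L:ell}(i), $u$ is then a non-zero point of order two.

Lift this deformation to the closure of a component of $Z\times_D\widehat Z$ dominating $D$. By Corollary \ref{C:finite}, the differentials $Q$ of the two relations are proportional, and so are those of their aspects on $E$. By Lemma \ref{L:ell}(iii), $\hat u=u$. Hence both sheaves become non-invertible on $E_0$. By the first case in the proof of Lemma \ref{L:detect}, they are both non-invertible along the whole divisor $\delta=0$ near this point. So $Z$ and $\widehat Z$ descend to families with the same image in $\M_{g-1}$. By the proof of (i), these families are $Z^{a,b}_{g-1}$ and $Z^{\hat a,\hat b}_{g-1}$. By induction $(a,b)=(\hat a,\hat b)$.

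(iii) If $\xi$ vanishes on a fibre over $x$, it is also a relation for $L(-x)$ or for $L(x)$. This gives a family of rank $a\ge3$ with the same image and a different value of $|\chi|$. After transposing it if necessary, we contradict (i) and (ii). \qed

Every divisor in $P_g$ is the image of a family. By transposing, and by removing base points if $h^0=2$, we may assume that this family is as in (i). So the $D^{a,b}_g$ are all the divisorial components of $P_g$, and they are distinct. The remaining assertions of Theorem \ref{T:list} follow from (iii), Lemma \ref{L:reduced}, Corollary \ref{C:finite} and Proposition \ref{P:plus}. \qed

\section{Proof of Theorem \ref{T:main}}\label{S:main}

Put $a=r+1$ and $b=g-n+r$, so that $2\le a\le b$ and $ab\le g$. We first exclude components of higher codimension, extending the argument of \cite{BS11}. We use Steffen's theorem (\cite{St}, Theorem 0.3) in the following form. Let an irreducible variety $\Lambda$ map properly onto $S$, and take a section of a relatively ample bundle of rank $g$ on $\Lambda$. Then every component of the image of its zero locus has dimension at least $\min(\dim S,\dim\Lambda-g)$.

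\begin{lemma}\label{L:pure}
Every component of $P^r_{g,n}$ is a divisor.
\end{lemma}

\proof Otherwise there is an irreducible \'etale chart $S$ of $\M_g$ on which $P^r_{g,n}$ is non-empty of codimension at least two. Let $\Lambda\to S$ parametrize the pairs $(L,[\xi])$, where $\deg L=n$, $h^0(L)\ge a$, and $\xi\in H^0(L)\otimes H^0(KL^{-1})$ has rank at most $a$. The bundle $\O(1)$ is relatively ample on $\Lambda$. The map $\mu_0$ is given by $g$ sections of it, and $P^r_{g,n}$ is the image of their zero locus.

Locally, $\Lambda$ is the inverse image under $M$ of the analogous variety $\Lambda_0$ over a space $H$ of matrices. Consider the quadruples $(M,V,W,[\xi])$, where $V\subset\ker M$ and $W\subset\ker{}^t\!M$ have dimensions $a$ and $b$, and $\xi\in V\otimes W$. They form a nonsingular irreducible variety, which maps properly and birationally onto $\Lambda_0$ with connected fibres. So $\Lambda_0$ is unibranch of dimension $\dim H-1$. Now $\Lambda$ is cut out by $\dim H$ equations in the product of $\Lambda_0$ with the universal Picard variety. Hence its components have dimension at least $4g-4$. By Grothendieck's connectedness theorem (\cite{Gr}, XIII.2.1), it cannot be locally disconnected by removing a subset of dimension less than $4g-5$.

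Let $\Lambda_1$ be the union of the components which dominate $S$, and $\Lambda_2$ the union of the others. By Steffen's theorem, $\mu_0$ has no zero on $\Lambda_1$. So the fibres of $\Lambda_1$ have dimension at most $g-1$. The non-empty fibres of $\Lambda_2$ have dimension at least $g$, so $\Lambda_2$ lies over $P^r_{g,n}$. Thus $\dim(\Lambda_1\cap\Lambda_2)\le4g-6$, and $\Lambda_1$ and $\Lambda_2$ are disjoint.

Take $C\in P^r_{g,n}$. The fibre of $\Lambda$ over $C$ meets $\Lambda_2$, and it maps onto $W^r_n(C)$ with connected fibres. So some connected component of $W^r_n(C)$ does not deform to the general curve. If $\rho>0$ this is impossible, because $W^r_n$ is non-empty and connected on every curve \cite{FL}. If $\rho=0$, then $W^r_n(C)$ is the inverse image of a cone of codimension $g$ under a section of an ample bundle on the Jacobian. Each connected component then contributes positively to the intersection number (\cite{Fu}, Theorem 12.1), and it deforms by conservation of number. This is again a contradiction. \qed

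Each component of $P^r_{g,n}$ is therefore the image of a family with $\chi=a-b$, with $h^0\ge a$, and of rank at most $a$.

If $a\ge3$, this family is some $Z_g^{a',b'}$, by Proposition \ref{P:class}. Its rank and its $h^0$ are both $a'$, so $(a',b')=(a,b)$. Hence $P^r_{g,n}=D^{a,b}_g$. Likewise $P^r_{g-1,n-1}=D^{a,b}_{g-1}$, by Theorem \ref{T:EH}(ii) if $ab=g$. Part (i) now follows from Theorem \ref{T:list}.

If $a=2$, the same argument gives $h^0=2$. On removing the base points we get $Z^{2,b'}_g$ with $b'\ge b$. Conversely, for a general member of such a family, adding $b'-b\le 2b'-4$ zeros of $\beta$ as base points gives a $g^1_n$ whose Petri map is not injective. Therefore
\[
P^1_{g,n}=\bigcup_{g-n+1\,\le\, b'\,\le\,(g+1)/2}D^{2,b'}_g ,
\]
and this union has $n-[g/2]$ distinct members. By Proposition \ref{P:W}, the closure of each contains the curves $T\cup Y$ for all pointed stable curves $Y$ of genus $g-2$, so it meets $\Delta_0$. This proves (ii). \qed

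\end{document}
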